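\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref,mathtools,amssymb,lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Brownian lines with arbitrary area tilts]
{Mass gap and edge limit of Brownian lines with arbitrary area tilts}
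\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study $n$ stationary non-intersecting Brownian lines above a wall, the
  $k$-th line from the top being penalized by $a_k$ times the area below it.
  The tilts $a_k>0$ are arbitrary, so that in general the model is neither
  determinantal nor confined. With $A_k=a_1+\dots+a_k$, we show that the
  spectral gap is comparable to $\min_{k\le n}A_k^{2/3}/k$, with universal
  constants. When the tilts are bounded away from zero, the lines seen from
  the top converge as $n\to\infty$ to an infinite Gibbsian line ensemble. It
  mixes exponentially if and only if $A_k$ grows at least like $k^{3/2}$. For
  $a_k=k^\alpha$ there is thus a transition at $\alpha=1/2$, inside the regime
  where the lines escape from the wall. For $0\le\alpha<1/2$ we find that
  correlations decay with the exponent $(2+2\alpha)/(1-2\alpha)$. Linear tilts
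  describe a one-dimensional jellium of fermions next to a charged wall.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

Proposed by Caputo, Ioffe and Wachtel \cite{CIWa,CIWb} as a model for the level
lines of an interface above a wall, an area-tilted line ensemble is a stack of
non-intersecting Brownian paths in which the $k$-th path pays $a_k$ times the
area below it. A single line is the diffusion of Ferrari and Spohn \cite{FSp}.
For many lines, two choices of tilts have been studied. With equal tilts the
lines are free fermions \cite{IVW} and the top line escapes from the wall.
Ferrari and Shlosman \cite{FSh} and Dimitrov and Serio \cite{DS} used the
determinantal structure to prove convergence, after centering, to the Airy line
ensemble, whose correlations decay like $t^{-2}$ \cite{PS}. With geometric tilts
$a_k=a\lambda^{k-1}$, $\lambda>1$, there is no such structure, but the stack
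stays near the wall and converges \cite{CIWa,CIWb}. In this case Dembo, Lubetzky
and Zeitouni \cite{DLZ} obtained a spectral gap for each fixed $n$, Caputo and
Ganguly \cite{CG} proved uniqueness and mixing, and Basu Roy Chowdhury, Caputo
and Ganguly \cite{BCG} described the Gibbs states. Recently Ganguly and Winstein
\cite{GW} proved exponential decay of correlations, and a gap uniform in $n$,
for $\lambda$ large enough.

The first model is integrable and massless, the second is confined and, at least
for large $\lambda$, massive. This leaves two problems. Which tilts produce a
mass gap? Is there a limit at all when the model is neither integrable nor
confined? In this work we solve the first problem for all positive tilts, and
the second for all tilts bounded away from zero. The gap turns out not to be a
consequence of confinement: for $a_k=k^\alpha$ confinement needs $\alpha>2$,
while the gap opens at $\alpha=1/2$. To our knowledge, neither the limit nor a
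gap bound was available for any unconfined ensemble with unequal tilts.

Our starting point is the work of Chafaï, García-Zelada and Jung \cite{CGJ} on
the edge of the classical one-dimensional jellium. By Baxter's identity
\cite{Bax}, the sorted particles are independent variables conditioned to be
ordered, each with its own linear tilt. Two consequences are drawn in
\cite{CGJ}. Next to a hard wall the spacings are independent, the $k$-th one
being exponential with rate proportional to the sum of the first $k$ tilts. And
the top of a large system can be squeezed, by stochastic domination, between
simpler systems. A line ensemble has the same structure, with paths in place of
real variables. The spacings are no longer independent, but we show that one can
be decoupled from the others at a bounded cost in energy. This is the only
\emph{a priori} estimate that we need. A squeezing argument then gives the edge
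limit.

The link between the two steps is a Brascamp\,--\,Lieb inequality in which the
convexity comes from the ordering constraint alone. Convexity of the ordered
sector was first exploited by Brascamp and Lieb \cite{BL75} for the jellium,
where the potential is strictly convex. The idea of bounding a variance by the
resistance of a random network, when strict convexity holds only at some places,
is used by Magazinov and Peled \cite{MP} for random surfaces. Here the potential
is linear, and the network appears only after some variables are integrated out.

We turn to the definitions. Let $n\ge1$, $a_1,\dots,a_n>0$, and
$W=\{x\in\dR^n:x_1>\dots>x_n>0\}$. With $x_{n+1}=0$, set
\[
  g_k(x)=x_k-x_{k+1},\qquad A_k=a_1+\dots+a_k,\qquad \ell_k=A_k^{-1/3}.
\]
Summation by parts gives
\begin{equation}\label{eq:V}
  V(x)=\sum_{k=1}^na_kx_k=\sum_{k=1}^nA_kg_k(x).
\end{equation}
The operator $H=-\frac12\Delta+V$ on $W$, with Dirichlet boundary conditions,
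has discrete spectrum. Its lowest eigenvalue $\cE$ is simple, with a normalized
eigenfunction $\psi>0$. The \emph{spectral gap} $\gamma_n$ is the distance from
$\cE$ to the next eigenvalue. The \emph{stationary ensemble}
$X=X^{(n)}$ is the process whose law on each interval $[s,t]$ has density
\begin{equation}\label{eq:law}
  \ee^{(t-s)\cE}\,\psi(X(s))\,\psi(X(t))\,
  \ee^{-\int_s^tV(X(r))\dd r}\,\ind\{X(r)\in W\text{ for all }r\in[s,t]\}
\end{equation}
with respect to Brownian motion started from Lebesgue measure. It is a
reversible diffusion with invariant law $\pi=\psi^2\dd x$, Dirichlet form
$\frac12\int|\nabla f|^2\dd\pi$ and spectral gap $\gamma_n$. We write $P_t$ for
its semigroup, $g_k(t)$ for $g_k(X(t))$, and $\dE f$, $\Var f$ for the mean and
variance of $f(X(0))$.

For $m\ge1$, let $\mathbf P^{x,y,h}_{s,t}$ be the law of $m$ independent Brownian
bridges from $x$ to $y$ on $[s,t]$, reweighted by
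$\exp(-\sum_{k\le m}a_k\int_s^tX_k)\ind\{X_1>\dots>X_m>h\}$, where the floor $h$
is a continuous function. An ensemble has the \emph{Gibbs property} if, for all
$m$ and $s<t$, this is the conditional law of its top $m$ lines on $[s,t]$ given
everything else, with $h=X_{m+1}$. The ensemble $X^{(n)}$ has this property, and
it is the limit of the finite-interval measures of \cite{CIWa}, see
Lemma~\ref{le:dom}.

\begin{example}[Quantum jellium next to a charged wall]\label{ex:jellium}
  Take $n$ spinless fermions on $(0,\infty)$ with Coulomb repulsion
  $-\frac12|x_i-x_j|$, attracted by a wall of charge $n-1+2\zeta$, where
  $\zeta>0$. On $W$, Baxter's identity reads
  \[
    -\frac12\sum_{i<j}|x_i-x_j|+\frac{n-1+2\zeta}{2}\sum_{i}x_i
    =\sum_{k}(k-1+\zeta)x_k .
  \]
  Antisymmetry amounts to Dirichlet conditions on $W$, as in \cite{BL75,JJ}. The
  Hamiltonian is therefore $H$ with $a_k=k-1+\zeta$. This is the quantum version
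  of the half-well gas of \cite{CGJ}, and $A_k=k(k-1+2\zeta)/2$ is the rate of
  the $k$-th spacing of that gas at unit temperature.
\end{example}

\begin{remark}[Scaling]\label{rk:scaling}
  For $s>0$, the ensemble with tilts $(s^3a_k)$ has the law of
  $s^{-1}X(s^2\,\cdot)$, and its gap is $s^2\gamma_n$.
\end{remark}

\subsection*{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:results} contains Theorems \ref{th:gap}, \ref{th:edge},
  \ref{th:decay} and Corollary \ref{cor:ex}.
\item Section \ref{sec:proofs} contains the proofs. We estimate the spacings in
  Section \ref{sec:spacings}, derive the Brascamp\,--\,Lieb inequality in
  Section \ref{sec:BL}, turn it into variance bounds in Section
  \ref{sec:variance}, and conclude in Section \ref{sec:final}.
\item Appendices \ref{ap:lc} and \ref{ap:dom} collect the facts on log-concavity
  and on stochastic domination that are used along the way.
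\end{itemize}

\section{Main results}\label{sec:results}

The first result is non-asymptotic. It assumes no monotonicity or regularity of
the tilts.

\begin{theorem}[Spectral gap]\label{th:gap}
  There are universal constants $0<c<C<\infty$ such that, for all $n\ge1$ and
  all $a_1,\dots,a_n>0$,
  \[
    c\,\min_{k\le n}\frac{A_k^{2/3}}{k}\;\le\;\gamma_n\;\le\;
    C\,\min_{k\le n}\frac{A_k^{2/3}}{k}.
  \]
\end{theorem}

\begin{remark}[Heuristics]
  The $k$-th spacing carries the pressure $A_k$ and has size $\ell_k$, so it
  should act as a spring of stiffness $A_k/\ell_k=\ell_k^{-4}$. Sound then needs
  a time $\ell_k^2$ to cross one spacing at depth $k$, and $k\ell_k^2$ to cross
  $k$ of them. The theorem says that the relaxation time is the largest of these
  times. This picture is not used in the proofs.
\end{remark}

Now fix an infinite sequence of tilts. We will see that $\dE X^{(n)}_1(0)$ is of
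order $\ell_1+\dots+\ell_n$, which may diverge. We therefore look at the stack
from its top, and set
\[
  Y^{(n)}_k(t)=X^{(n)}_k(t)-\dE X_1^{(n)}(0).
\]

\begin{theorem}[Line ensemble at the edge]\label{th:edge}
  Suppose that $\inf_ka_k>0$. Then $Y^{(n)}$ converges in law as $n\to\infty$,
  for locally uniform convergence of finitely many lines, to an ensemble
  $Y=(Y_k)_{k\ge1}$. It is stationary, non-intersecting, and has the Gibbs
  property. All moments at fixed times converge.
\end{theorem}

The \emph{mass} $\gamma_\infty$ of $Y$ is the supremum of the $\gamma\ge0$ such
that
\begin{equation}\label{eq:mix}
  |\Cov(F,G)|\le\ee^{-\gamma t}\sqrt{\Var F\,\Var G}
\end{equation}
for all $t\ge0$ and all square integrable functions $F$ of $Y|_{(-\infty,0]}$
and $G$ of $Y|_{[t,\infty)}$.

\begin{theorem}[Decay of correlations]\label{th:decay}
  Suppose that $\inf_ka_k>0$.
  \begin{itemize}
  \item With universal constants $0<c<C<\infty$,
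    \[
      c\,\inf_{k\ge1}\frac{A_k^{2/3}}{k}\;\le\;\gamma_\infty\;\le\;
      C\,\inf_{k\ge1}\frac{A_k^{2/3}}{k}.
    \]
    In particular $Y$ is massive if and only if $\inf_kA_k/k^{3/2}>0$.
  \item If $A_k\asymp k^{1+\alpha}$ for some $0\le\alpha<1/2$, then for $t\ge1$,
    \[
      \sup_{k\ge1}\Cov\big(Y_k(0),Y_k(t)\big)\asymp
      t^{-\frac{2+2\alpha}{1-2\alpha}} .
    \]
  \end{itemize}
\end{theorem}

Here $\asymp$ means that the ratio is bounded above and below by positive
constants. For $\alpha=0$ the exponent is $2$, in agreement with the Airy line
ensemble. It diverges as $\alpha\uparrow1/2$.

\begin{corollary}[Two families of tilts]\label{cor:ex}\
  \begin{itemize}
  \item Let $a_k=k^\alpha$ with $\alpha\ge0$. Then
    $\gamma_n\asymp\min(1,n^{(2\alpha-1)/3})$, while $\dE X_1^{(n)}(0)$ is
    bounded only for $\alpha>2$.
  \item For the jellium of Example \ref{ex:jellium},
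    $\gamma_n\asymp\min(\zeta^{2/3},\zeta^{1/3})$ uniformly in $\zeta>0$ and
    $n\ge\zeta$. For fixed $\zeta$, the outermost fermion is at distance of
    order $n^{1/3}$ from the wall, and the gas seen from its mean position has a
    massive limit.
  \end{itemize}
\end{corollary}

\begin{remark}[Scope]
  Geometric tilts are covered as well, with no restriction on $\lambda>1$, but
  the point of the theorems is the unconfined range. The lower bound in the
  second part of Theorem \ref{th:decay} concerns the supremum over the lines.
  We do not prove it for the top line alone. We also make no attempt to classify
  the Gibbs states, or to obtain reasonable numerical constants.
\end{remark}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Spacings}\label{sec:spacings}

The next proposition replaces the Rényi-type representation of \cite{CGJ}. Let
$\omega=2.338\ldots$ be the lowest Dirichlet eigenvalue of $-\dd^2/\dd y^2+y$ on
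$(0,\infty)$. Write $\partial_k=\partial_{x_k}$ and
$D_k=\partial_1+\dots+\partial_k$. Norms are in $\mathrm L^2(W)$, and $q$ is the
quadratic form of $H$.

\begin{proposition}[Rényi-type bounds]\label{pr:renyi}
  For every $k\le n$:
  \begin{enumerate}[(a)]
  \item $\ell_k/7\le\dE g_k\le\omega\ell_k$ and
    $\dE g_k^{-2}\le16\,\omega\ell_k^{-2}$;
  \item $\|\partial_k\psi\|^2\le4\omega A_k^{2/3}$ and
    $\|D_k\psi\|^2\le2\omega kA_k^{2/3}$;
  \item $\dE\exp\big(A_k\int_Jg_k(t)\dd t\big)\le\exp(\omega A_k^{2/3}|J|)$ for
    every finite union $J$ of bounded intervals.
  \end{enumerate}
\end{proposition}

\begin{proof}
  In the variables $g_1,\dots,g_n$ the set $W$ is an orthant, and
  $\partial_i=\partial_{g_i}-\partial_{g_{i-1}}$ with $\partial_{g_0}=0$. We cut
  the stack below line $k$. Let $\cE_k^+$ and $\cE_k^-$ be the bottoms of the
  forms
  \[
    \frac12\sum_{i\le k}\|\partial_i\varphi\|^2+\sum_{j<k}A_j\int g_j\varphi^2
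    \qquad\text{and}\qquad
    \frac12\sum_{i>k}\|\partial_i\varphi\|^2+\sum_{j>k}A_j\int g_j\varphi^2,
  \]
  acting on Dirichlet functions of $(g_1,\dots,g_{k-1})$ and of
  $(g_{k+1},\dots,g_n)$ respectively. We agree that
  $\cE_0^+=\cE_1^+=\cE_n^-=A_0=0$.

  For an upper bound on $\cE$, make $g_k$ independent of the rest: take a real
  trial function $\varphi^+(g_1,\dots,g_{k-1})\chi(g_k)
  \varphi^-(g_{k+1},\dots,g_n)$ with normalized factors. The cross terms of the
  kinetic energy that involve $\partial_{g_k}$ vanish, since $\int\chi\chi'=0$.
  The factor $\chi$ contributes at most $\int(\chi'^2+A_ky\chi^2)\dd y$, whose
  infimum is $\omega A_k^{2/3}$. The same argument applies to $\cE_k^+$. Hence
  \begin{equation}\label{eq:cutup}
    \cE\le\cE_k^++\omega A_k^{2/3}+\cE_k^-
    \qquad\text{and}\qquad
    \cE_k^+\le\cE_{k-1}^++\omega A_{k-1}^{2/3}.
  \end{equation}

  For a lower bound, extend $\varphi$ by zero outside $W$ and write
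  \[
    \sum_{i\le k}|\partial_i\varphi|^2=\frac1k|D_k\varphi|^2
    +\sum_{i\le k}\Big|\partial_i\varphi-\frac1kD_k\varphi\Big|^2 .
  \]
  The last sum is the kinetic term of the first form, applied to $\varphi$ at
  fixed $x_1+\dots+x_k$ and fixed $x_{k+1},\dots,x_n$. The second form applies
  at fixed $x_1,\dots,x_k$. By \eqref{eq:V} and \eqref{eq:cutup},
  \begin{equation}\label{eq:cutlow}
    q(\varphi)-A_k\int g_k\varphi^2-\frac{\|D_k\varphi\|^2}{2k}
    \ge(\cE_k^++\cE_k^-)\|\varphi\|^2\ge(\cE-\omega A_k^{2/3})\|\varphi\|^2 .
  \end{equation}
  Taking $\varphi=\psi$ gives the upper bounds on $\dE g_k$ and $\|D_k\psi\|$.
  Treating in the same way the lines above and below line $k$ gives
  $\cE\ge\cE_{k-1}^++\frac12\|\partial_k\psi\|^2+\cE_k^-$. With \eqref{eq:cutup}
  and $A_{k-1}\le A_k$, this proves (b). Hardy's inequality in the variable
  $x_k$ gives $\dE g_k^{-2}\le4\|\partial_k\psi\|^2$, and Jensen's inequality
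  then gives $\dE g_k\ge(16\omega)^{-1/2}\ell_k\ge\ell_k/7$.

  By the Feynman\,--\,Kac formula, the expectation in (c) equals
  $\langle\psi,\Pi\psi\rangle$. Here $\Pi$ is a product of operators
  $\ee^{-t(H-A_kg_k-\cE)}$, one for each interval of $J$, and of contractions
  $\ee^{-t(H-\cE)}$ in between. By \eqref{eq:cutlow} the former have norm at
  most $\exp(\omega A_k^{2/3}t)$.
\end{proof}

All our lower bounds on correlations come from dilating the top $k$ spacings.

\begin{proposition}[Susceptibility]\label{pr:susc}
  Let $k\le n$ and $F_k=X_1+\dots+X_k$. With a universal $c>0$,
  \[
    \chi_k:=\int_0^\infty\Cov\big(F_k(0),F_k(t)\big)\dd t\ge c\,k^3\ell_k^4 .
  \]
\end{proposition}

\begin{proof}
  For small $r$ let $\psi_r(x)=(1-r)^{k/2}\psi(y)$, where
  $y_i=x_{k+1}+(1-r)(x_i-x_{k+1})$ for $i\le k$ and $y_i=x_i$ for $i>k$. Passing
  from $\psi^2$ to $\psi_r^2$ divides $g_1,\dots,g_k$ by $1-r$. In the kinetic
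  energy, $\partial_i\psi$ becomes $(1-r)\partial_i\psi$ for $i\le k$, and
  $\partial_{k+1}\psi$ becomes $\partial_{k+1}\psi+rD_k\psi$ if $k<n$. So
  $q(\psi_r)$ is a rational function of $r$, minimal at $r=0$. Thus
  $q(\psi_r)=\cE+Kr^2+O(r^3)$, where by Proposition \ref{pr:renyi}
  \[
    K\le\frac12\sum_{i\le k}\|\partial_i\psi\|^2+\frac12\|D_k\psi\|^2
    +\sum_{j\le k}A_j\dE g_j\le4\omega k\ell_k^{-2}.
  \]
  Let $\tilde F=x_1+\dots+x_k-\dE F_k(0)$. Then
  $\int\tilde F\psi_r^2=br/(1-r)$ with
  $b=\sum_{j\le k}j\,\dE g_j\ge k^2\ell_k/14$.

  Write $\psi_r=\rho\psi+\varphi_r$ with $\varphi_r\perp\psi$ and $|\rho|\le1$.
  Then $q(\varphi_r)-\cE\|\varphi_r\|^2=Kr^2+O(r^3)$. As $\gamma_n>0$, both
  $\|\varphi_r\|^2$ and $\int V\varphi_r^2$ are $O(r^2)$, hence so is
  $\int\tilde F\varphi_r^2$. Since
  $\chi_k=\langle\tilde F\psi,(H-\cE)^{-1}\tilde F\psi\rangle$, the
  Cauchy\,--\,Schwarz inequality gives, for $r>0$,
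  \[
    br+O(r^2)=2\rho\langle\tilde F\psi,\varphi_r\rangle
    \le2\sqrt{\chi_k\,(Kr^2+O(r^3))}.
  \]
  Letting $r\to0$ yields $\chi_k\ge b^2/(4K)$.
\end{proof}

\subsection{Convexity from the ordering constraint}\label{sec:BL}

In this subsection and the next we fix $\theta\in[2/3,1]$ and assume that
\begin{equation}\label{eq:H}
  A_k^{2/3}\ge4k^\theta\quad\text{for all }k\le n.\tag{$\mathrm H_\theta$}
\end{equation}
Constants depend on $\theta$ only. Set
$\tau_k=2^{-\lfloor\theta\lfloor\log_2k\rfloor\rfloor}$, so that $\tau_k\le1$
and $k^{-\theta}\le\tau_k\le4k^{-\theta}$. The \emph{cells} of line $k$ are the
open intervals, indexed by $i\ge0$,
\[
  I_{k,i}=i\tau_k+\big(0,\tfrac{\tau_k}4\big)\quad\text{if $k$ is odd},\qquad
  I_{k,i}=i\tau_k+\big(\tfrac{\tau_k}2,\tfrac{3\tau_k}4\big)
  \quad\text{if $k$ is even}.
\]
\emph{Cells of consecutive lines are disjoint.} This is clear if
$\tau_{k+1}=\tau_k$. Otherwise $k$ is odd and $\tau_{k+1}=\tau_k/2$, and modulo
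$\tau_k$ the cells of line $k+1$ are $(\frac14,\frac38)\tau_k$ and
$(\frac34,\frac78)\tau_k$.

For a cell $I=(t',t'')$ of line $k$, let $\phi_I$ be the symmetric tent function
of height $1$ on $I$, and set
\[
  \sigma_I=\frac{\sqrt{|I|}}2,\qquad
  s_I=X_k\Big(\frac{t'+t''}2\Big)-\frac{X_k(t')+X_k(t'')}2,\qquad
  s_I^-=s_I-\min_{t\in I}\frac{g_k(t)}{\phi_I(t)} .
\]
The minimum is attained, because $g_k>0$ at the ends of $I$. Let $t_I$ be the
first minimizer. If we push line $k$ down by a multiple of $\phi_I$, it meets
the line or wall below it when $s_I$ reaches $s_I^-$, and does so at time $t_I$.
With $M=80$, we call $I$ \emph{good} if $s_I^-\ge-M\sigma_I$, and \emph{bad}
otherwise. Let $d_{k,i}\ge1$ be such that $I_{k,i+d_{k,i}-1}$ is the first good
cell among $I_{k,i},I_{k,i+1},\dots$, and for $N,T\ge1$ put
\[
  \xi_{k,N}=\frac1N\sum_{i=0}^{N-1}d_{k,i}^2,\qquad
  \xi(T)=\sup\big\{\xi_{k,N}:N\ge T,\ k\le\min(n,64N^3)\big\}\ge1 .
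\]

\begin{lemma}[Bad cells are sparse]\label{le:bad}
  All the $d_{k,i}$ are almost surely finite, and
  $\dE(\xi(T)-6)_+\le C\exp(-T^{1/5})$ for $T\ge1$.
\end{lemma}

\begin{proof}
  Consider $m$ given cells of line $k$, and let $w=A_k^{2/3}\tau_k/4$. By
  \eqref{eq:H}, $w\ge1$. We have $\min_Ig_k/\phi_I\le2|I|^{-1}\int_Ig_k$. So if
  the $m$ cells are all bad, then
  \[
    \sum_IA_k\int_Ig_k>\frac{Mw^{3/2}}8\,m
    \qquad\text{or}\qquad
    -\sum_I\frac{s_I}{\sigma_I}>\frac{M}2\,m .
  \]
  By Proposition \ref{pr:renyi}(c), the first event has probability at most
  $\exp(-mw(M\sqrt w/8-\omega))\le\ee^{-7m}$. By Lemma \ref{le:incr}, the second
  has probability at most $\exp(-M^2m/8)$. Therefore
  \begin{equation}\label{eq:product}
    \dP(\text{$m$ given cells of line $k$ are all bad})\le\ee^{-6m},
  \end{equation}
  and the $d_{k,i}$ are finite.

  Let $\eta_L$ be the fraction of the indices $i<N$ with $d_{k,i}>L$. Then
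  $\xi_{k,N}=1+\sum_{L\ge1}(2L+1)\eta_L$. If $\eta_L>L^{-3}$, there are
  $m=\lceil N/L^4\rceil$ disjoint runs of $L$ bad cells that start at indices
  below $N$. By \eqref{eq:product},
  \[
    \dP(\eta_L>L^{-3})\le\binom Nm\ee^{-6Lm}\le(\ee L^4\ee^{-6L})^m
    \le\ee^{-2Lm}\le\ee^{-L-N^{1/4}},
  \]
  where we used $Lm\ge\max(L,N/L^3)\ge N^{1/4}$. Since $\eta_L\le1$ and
  $1+\sum_L(2L+1)L^{-3}<6$, we get $\dE(\xi_{k,N}-6)_+\le C\exp(-N^{1/4})$. It
  remains to sum over $k\le64N^3$ and $N\ge T$.
\end{proof}

For an integer $R$ and $u\in\mathrm H^1([0,R];\dR^n)$, set $u_k=0$ for $k>n$ and
$v_k=u_k-u_{k+1}$. We define the random quadratic form
\[
  Q_R(u)=\int_0^R|\dot u|^2\dd t
  +\sum_{k=1}^n\frac1{\tau_k}\sum_{I}v_k(t_I)^2 ,
\]
where the inner sum is over the good cells of line $k$ contained in $[0,R]$. It
is the energy of an electrical network in which each line is a wire and each
good cell is a resistor joining a line to the next one.

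\begin{proposition}[Brascamp\,--\,Lieb inequality for ordered lines]\label{pr:BL}
  Let $f$ be Lipschitz on $W$. Let $G\ge0$ be a random variable such that almost
  surely, for all large enough $R$,
  \begin{equation}\label{eq:resist}
    \big(\nabla f(X(0))\cdot u(0)\big)^2\le G\,Q_R(u)\quad\text{for all }u.
  \end{equation}
  Then $\Var f\le C\,\dE G$, with $C$ universal.
\end{proposition}

\begin{proof}
  Fix $R$ and $\varepsilon>0$, and let $\dP^\varepsilon$ have density
  $Z_\varepsilon^{-1}\exp(-\varepsilon|X(0)|^2/2)$ with respect to $\dP$. Take
  $p$ so large that the grid $2^{-p}\mathbb Z$ contains the ends and midpoints
  of all cells. On $[0,R]$ write $X=y+b$, where $y$ is the linear interpolation
  of $X$ on this grid. We condition on $b$, so that $y$ ranges over a
  finite-dimensional space. We decompose further
  \[
    y=z+\sum_Is_I\,\phi_I\,e_{k(I)},
  \]
  where $I$ runs over all cells in $[0,R]$, $k(I)$ is the line of $I$, and
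  $(e_k)$ is the canonical basis. The path $z$ lies in the subspace on which all
  the linear forms $s_I$ vanish. Note that $z(0)=X(0)$, $z(R)=X(R)$, and
  \[
    \int_0^R|\dot y|^2=\int_0^R|\dot z|^2+\sum_I\frac{s_I^2}{\sigma_I^2},
    \qquad
    \int_0^RV(y)=\int_0^RV(z)+\sum_I\mu_I\frac{s_I}{\sigma_I},
  \]
  with $\mu_I=a_{k(I)}\sigma_I|I|/2>0$.

  \emph{Integrating out the tents.} Cells of consecutive lines are disjoint, so
  no ordering constraint involves two of the $s_I$. The constraints that involve
  $s_I$ read $s_I^-<s_I<s_I^+$. Here, with $k=k(I)$,
  \[
    s_I^-=\max_{t\in I}\frac{-g_k(z(t)+b(t))}{\phi_I(t)},\qquad
    s_I^+=\min_{t\in I}\frac{g_{k-1}(z(t)+b(t))}{\phi_I(t)},
  \]
  and $s_I^+=+\infty$ if $k=1$. The first is convex in $z$ and the second is
  concave. The other constraints restrict $z$ to an open convex set. By
  \eqref{eq:law}, the conditional density of $z$ is thus proportional to
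  $\ee^{-U}$ on an open convex set, where
  \[
    U(z)=\frac12\int_0^R|\dot z|^2+\frac\varepsilon2|z(0)|^2+U_0(z)
    +\sum_Ih(\alpha_I,\beta_I),\qquad
    \alpha_I=\frac{s_I^-}{\sigma_I}+\mu_I,\quad
    \beta_I=\frac{s_I^+}{\sigma_I}+\mu_I .
  \]
  The function $h$ is that of Lemma \ref{le:trunc}, and
  $U_0(z)=\int_0^RV(z)-\log\psi(z(0))-\log\psi(z(R))$ is convex by Lemma
  \ref{le:incr}.

  \emph{The Hessian.} The function $h$ is convex, increasing in its first
  variable and decreasing in its second. So each $h(\alpha_I,\beta_I)$ is convex
  in $z$. At a point where $\alpha_I$ and $\beta_I$ have second order
  expansions, hence almost everywhere, its Hessian in a direction $u$ is at
  least $\nabla^2h$ evaluated on $(\nabla\alpha_I\cdot u,\nabla\beta_I\cdot u)$.
  The maximum defining $s_I^-$ is attained at $t_I$, so at such a point
  \[
    \nabla\alpha_I\cdot u=-\frac{v_k(t_I)}{\sigma_I\phi_I(t_I)} .
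  \]
  Being good is a property of $(z,b)$, and it implies $\alpha_I\ge-M$. Since
  $\phi_I\le1$ and $\sigma_I^2=\tau_k/16$, Lemma \ref{le:trunc} shows that
  almost everywhere
  \[
    \nabla^2U(u,u)\ge\kappa\,Q_R(u)+\varepsilon|u(0)|^2,\qquad
    \kappa=8\ee^{-M^2/2}.
  \]
  The right-hand side is positive definite, uniformly in $z$.

  \emph{Conclusion.} We apply Lemma \ref{le:BL} to the function $f(z(0))$. The
  integrand there is always at most $\|\nabla f\|_\infty^2/\varepsilon$. It is
  at most $G/\kappa$ on the event $B_R$ that \eqref{eq:resist} holds for this
  $R$. Hence
  \[
    \dE^\varepsilon\Var^\varepsilon(f\mid b)\le Z_\varepsilon^{-1}
    \big(\kappa^{-1}\dE G+\varepsilon^{-1}\|\nabla f\|_\infty^2\,
    \dP(B_R^c)\big).
  \]
  As $p\to\infty$, the $\sigma$-fields generated by $b$ decrease to the tail
  field of the Lévy\,--\,Ciesielski coefficients. This field is trivial, because
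  on $[0,R]$ the law $\dP^\varepsilon$ is absolutely continuous with respect to
  Brownian motion with a Gaussian starting point. By backward martingale
  convergence, the left-hand side tends to $\Var^\varepsilon f$. Let
  $R\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Variance inequalities}\label{sec:variance}

We now estimate resistances in the network. We write
$\av{u}{S}=S^{-1}\int_0^Su\,\dd t$, and $Q=Q_R$ with $R$ large enough to contain
the finitely many cells that occur below. Let
\[
  q_k=\int_0^R\dot v_k^2\,\dd t+\frac1{\tau_k}\sum_{I\text{ good}}v_k(t_I)^2,
  \qquad\text{so that}\qquad\sum_kq_k\le4Q(u).
\]

\begin{lemma}[Crossing one layer]\label{le:layer}
  If $S\ge\tau_k$ and $N=\lceil S/\tau_k\rceil$, then
  $\av{v_k}{S}^2\le8\,\xi_{k,N}\,\tau_k^2\,q_k/S$.
\end{lemma}

\begin{proof}
  We drop the index $k$. Let $J_j=[j\tau,(j+1)\tau]$ and
  $r_j=\ind\{I_j\text{ good}\}\,|v(t_{I_j})|+\int_{J_j}|\dot v|$, so that
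  $\sum_jr_j^2\le2\tau q$. For $t\in J_i$, travelling to the next good cell
  gives $|v(t)|\le\sum_{i\le j<i+d_i}r_j$. Hence
  \[
    \int_0^S|v|\le\tau\sum_jw_jr_j,\qquad
    w_j=\#\{i<N:i\le j<i+d_i\}.
  \]
  The sum $\sum_jw_j^2$ counts triples $(i,i',j)$. If $i\le i'$, then both $i'$
  and $j$ lie in $[i,i+d_i)$. So $\sum_jw_j^2\le2\sum_{i<N}d_i^2=2N\xi_{k,N}$.
  We conclude with the Cauchy\,--\,Schwarz inequality and $N\le2S/\tau$.
\end{proof}

\begin{proposition}[Three variance bounds]\label{pr:var}
  Assume \eqref{eq:H}, and let $f$ be Lipschitz on $W$.
  \begin{enumerate}[(a)]
  \item If $\theta=1$ and $|\nabla f|\le1$, then $\Var f\le C$.
  \item If $\theta<1$ and $\sum_k|\partial_kf|\le1$, then for all $T\ge1$,
    \[
      \Var f\le CT\,\dE|\nabla f|^2+CT^{-\nu},\qquad\nu=\frac{\theta}{1-\theta}.
    \]
  \item If $\theta<1$, then $\Var X_j(0)\le Cj^{-1/4}$ for all $j\le n$.
  \end{enumerate}
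\end{proposition}

\begin{proof}
  For every $k$ and $T>0$,
  \begin{equation}\label{eq:horiz}
    (u_k(0)-\av{u_k}{T})^2\le T\int_0^T\dot u_k^2 .
  \end{equation}
  If $S\ge T\ge1$, then $N=\lceil S/\tau_k\rceil$ satisfies $N\ge T$ and
  $N\ge k^{1/3}/4$, so $\xi_{k,N}\le\xi(T)$. Copson's inequality
  \cite[Theorem 331]{HLP} states that
  $\sum_j(\sum_{k\ge j}c_k)^2\le4\sum_kk^2c_k^2$. With Lemma \ref{le:layer} it
  gives, for $T\ge1$ and every integer $K\ge1$,
  \begin{equation}\label{eq:hardy}
    \sum_{j<K}\big(\av{u_j}{T}-\av{u_K}{T}\big)^2
    \le4\sum_{k<K}k^2\av{v_k}{T}^2\le C\,\xi(T)\,\frac{K^{2-2\theta}}T\,Q(u).
  \end{equation}

  (a) Take $T=1$ and $K=n+1$. Then \eqref{eq:horiz} and \eqref{eq:hardy} give
  $|u(0)|^2\le C\xi(1)Q(u)$. Apply Proposition \ref{pr:BL} and Lemma
  \ref{le:bad}.

  For (b) and (c) we need the resistance from a window of line $j$ to the wall.
  Let $\theta<1$ and $T\ge\tau_j$. We widen the window as we descend, using
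  $S_k=T+k^{1-\theta}-j^{1-\theta}$ for $k\ge j$. Since $u_{n+1}=0$,
  \[
    \av{u_j}{T}=\sum_{k=j}^n\Big[\av{v_k}{S_k}
    +\av{u_{k+1}}{S_k}-\av{u_{k+1}}{S_{k+1}}\Big].
  \]
  For $S<S'$, an integration by parts and the Cauchy\,--\,Schwarz inequality
  give
  \[
    (\av{u_k}{S}-\av{u_k}{S'})^2\le\frac{(S'-S)^2}{3S'}\int_0^{S'}\dot u_k^2 .
  \]
  Also $S_{k+1}-S_k\le k^{-\theta}$. Let $\xi$ be an upper bound for the
  $\xi_{k,N}$ with $j\le k\le n$ and $N=\lceil S_k/\tau_k\rceil$. By Lemma
  \ref{le:layer} and the Cauchy\,--\,Schwarz inequality,
  \begin{equation}\label{eq:deep}
    \av{u_j}{T}^2\le C\xi\,Q(u)\sum_{k\ge j}\frac{k^{-2\theta}}{S_k}
    \le C\xi\,Q(u)\,j^{-\theta}\log\Big(2+\frac{j^{1-\theta}}T\Big).
  \end{equation}
  In the last step we used $S_k\ge T+c(k-j)j^{-\theta}$ for $k\le2j$, and
  $S_k\ge ck^{1-\theta}$ for $k>2j$.

  (b) Let $K=\lceil T^{1/(1-\theta)}\rceil$. For $j\ge K$, \eqref{eq:deep} gives
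  $\av{u_j}{T}^2\le C\xi(T)K^{-\theta}Q(u)$. With $\mathsf b=\nabla f(X(0))$, we
  write
  \[
    \mathsf b\cdot u(0)=\mathsf b\cdot(u(0)-\av{u}{T})
    +\sum_{j<K}\mathsf b_j\big(\av{u_j}{T}-\av{u_K}{T}\big)
    +\sum_j\mathsf b_j\av{u_{\max(j,K)}}{T}.
  \]
  We bound the first two terms by \eqref{eq:horiz} and \eqref{eq:hardy}, and the
  third using $\sum_j|\mathsf b_j|\le1$. So \eqref{eq:resist} holds with
  $G=C\xi(T)(T|\mathsf b|^2+T^{-\nu})$. Since $|\mathsf b|\le1$, Lemma
  \ref{le:bad} gives
  \[
    \dE G\le6C\big(T\,\dE|\nabla f|^2+T^{-\nu}\big)+C'T\exp(-T^{1/5}),
  \]
  and the last term is $O(T^{-\nu})$.

  (c) Take $T=4j^{-1/4}\ge\tau_j$. For $k\ge j$ we have
  $S_k/\tau_k\ge k^{\theta-1/4}\ge k^{1/3}$, so \eqref{eq:deep} holds with
  $\xi=\xi(1)$. Together with \eqref{eq:horiz}, it gives
  $u_j(0)^2\le C\xi(1)j^{-1/4}Q(u)$.
\end{proof}

Part (b) is a weak Poincaré inequality in the sense of Röckner and Wang
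\cite{RW}, and it yields decay in the usual way.

\begin{proposition}[Polynomial decay, uniformly in $n$]\label{pr:poly}
  Assume \eqref{eq:H} with $\theta<1$. Then for all $j\le n$ and $t\ge0$,
  \[
    0\le\Cov(X_j(0),X_j(t))\le C(1+t)^{-\nu}.
  \]
\end{proposition}

\begin{proof}
  Let $f_t=P_tx_j$ and $\Psi(t)=\Var f_t=\Cov(X_j(0),X_j(2t))$. By the spectral
  theorem $\Psi$ is non-increasing and convex, so that
  $\dE|\nabla f_t|^2=-\Psi'(t)\le2\Psi(t/2)/t$. By Lemma \ref{le:dom}(c),
  $\sum_k|\partial_kf_t|\le1$. We apply Proposition \ref{pr:var}(b) with
  $T=\delta t$, where $2C\delta=2^{-\nu-1}$. For $t\ge1/\delta$ this gives
  \[
    t^\nu\Psi(t)\le\tfrac12(t/2)^\nu\Psi(t/2)+C'.
  \]
  Since $\Psi\le\Psi(0)\le C$ by Proposition \ref{pr:var}(c), it follows by
  induction on dyadic intervals that $t^\nu\Psi(t)$ is bounded.
\end{proof}

\subsection{Proofs of Theorems \ref{th:gap}, \ref{th:edge}, \ref{th:decay} and
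  Corollary \ref{cor:ex}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:gap}]
  The Poincaré inequality gives $\Var F_k(0)\le k/(2\gamma_n)$. Hence
  $\chi_k\le\Var F_k(0)/\gamma_n\le k/(2\gamma_n^2)$, and Proposition
  \ref{pr:susc} yields $\gamma_n\le C/(k\ell_k^2)$ for every $k\le n$. This is
  the upper bound.

  For the lower bound we may assume, by Remark \ref{rk:scaling}, that
  $\min_kA_k^{2/3}/k=4$. Then \eqref{eq:H} holds with $\theta=1$. By Proposition
  \ref{pr:var}(a), every $1$-Lipschitz function has variance at most $C$ under
  the log-concave measure $\pi$. By Theorem \ref{th:milman}, $\gamma_n$ is at
  least a universal constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:edge}]
  By scaling we assume $a_k\ge8$ for all $k$. Then \eqref{eq:H} holds with
  $\theta=2/3$ for every $n$. By Propositions \ref{pr:renyi}(a) and
  \ref{pr:var}(c), each $Y_k^{(n)}(0)$ has mean and variance bounded in $n$.
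  These variables are log-concave, so they have uniform exponential tails. With
  Lemma \ref{le:incr}, this gives tightness and uniform integrability. We must
  show that there is only one limit point. The idea is that line $m+1$ is almost
  flat, so that the top $m$ lines are squeezed between two copies of $X^{(m)}$.

  \emph{A deep line is almost flat.} For $n>m\ge2$, let
  $c_{n,m}=\dE X^{(n)}_{m+1}(0)$ and $\varphi_m(t)=m^{-1/10}+t^2/m$. Consider
  the event
  \[
    B=\big\{|X^{(n)}_{m+1}(t)-c_{n,m}|\le\varphi_m(t)\text{ for all }t\in\dR\big\}.
  \]
  The variable $X^{(n)}_{m+1}(t)$ is log-concave with standard deviation at most
  $Cm^{-1/8}$. By Lemma \ref{le:incr}, the oscillation of this line on an
  interval of length $1/m$ has Gaussian tails at scale $m^{-1/2}$. A union bound
  over these intervals gives
  \[
    \sup_{n>m}\dP(B^c)\le C\sum_{t\in\mathbb Z/m}
    \Big(\ee^{-cm^{1/8}\varphi_m(t)}+\ee^{-cm\varphi_m(t)^2}\Big)
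    =:\varepsilon_m\xrightarrow[m\to\infty]{}0 .
  \]

  \emph{Squeezing.} Call \emph{test function} a bounded, Lipschitz,
  non-decreasing function $\Phi$ of finitely many values $X_k(t)$. Fix one, take
  $m$ larger than the indices involved, and fix $x^0$ with
  $x^0_1>\dots>x^0_m>0$. Condition on line $m+1$ and on $X^{(n)}(\pm T)$. On
  $B$, the floor of the top $m$ lines lies between $c_{n,m}-\varphi_m$ and
  $c_{n,m}+\varphi_m$. With probability tending to $1$ as $T\to\infty$, their
  boundary values lie between $c_{n,m}-\varphi_m(T)+x^0$ and
  $c_{n,m}+\varphi_m(T)+x^0$. By Lemma \ref{le:CIW}, they are then
  stochastically between the two systems with these floors and boundary values.

  By Lemma \ref{le:dom}(d), subtracting the floor $c_{n,m}\pm\varphi_m$ from
  such a system gives $m$ lines above the zero wall, with boundary values $x^0$
  and tilts $a_k\mp2/m$. These tilts lie between $(1-1/m)a_k$ and $(1+1/m)a_k$.
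  Let $s_\pm=(1\pm1/m)^{1/3}$ and
  $Z^\pm=s_\mp^{-1}X^{(m)}(s_\mp^2\,\cdot)\pm\varphi_m$. Letting $T\to\infty$
  and using Lemma \ref{le:dom}(a,b) and Remark \ref{rk:scaling}, we get for
  every constant $h\in\dR$,
  \[
    \dE\Phi(Z^--h)-2\varepsilon_m\|\Phi\|_\infty
    \le\dE\Phi(X^{(n)}-c_{n,m}-h)
    \le\dE\Phi(Z^+-h)+2\varepsilon_m\|\Phi\|_\infty .
  \]
  Now $|s_\pm-1|\le C/m$, while $\dE X_1^{(m)}(0)\le Cm^{2/3}$ by Proposition
  \ref{pr:renyi}(a). With Lemma \ref{le:incr}, it follows that
  $\dE|Z_k^\pm(t)-X_k^{(m)}(t)|\to0$ for fixed $k$ and $t$. Choosing
  $h=\dE X_1^{(m)}(0)$, we find constants $b_{n,m}$, which do not depend on
  $\Phi$, such that
  \begin{equation}\label{eq:cauchy}
    \sup_{n>m}\big|\dE\Phi(Y^{(n)}+b_{n,m})-\dE\Phi(Y^{(m)})\big|
    \xrightarrow[m\to\infty]{}0 .
  \end{equation}

  \emph{The limit.} Let $Y$ and $Y'$ be limits along two subsequences. Let
  $m\to\infty$ along the second, and choose $n=n(m)>m$ along the first. Test
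  functions approximate indicators of upper orthants. So \eqref{eq:cauchy} shows
  that $Y^{(n)}+b_{n,m}\to Y'$ in finite-dimensional distributions. The
  $b_{n,m}$ are then bounded, and $Y'$ has the law of $Y+b$ for a constant $b$.
  Both $Y_1(0)$ and $Y_1'(0)$ are centered, so $b=0$.

  Stationarity is clear. By Proposition \ref{pr:renyi}(a) and Fatou's lemma, the
  lines of $Y$ are strictly ordered at each fixed time. The kernel
  $\mathbf P^{x,y,h}_{s,t}$ is weakly continuous in $(x,y,h)$ as long as the
  boundary values are strictly ordered above $h$. Indeed, Brownian bridges
  almost surely do not touch each other, or a given continuous curve, without
  crossing, see \cite{CH}. So the Gibbs property passes to the limit, and it
  implies that the lines never meet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:decay}]
  By the Markov property, $X^{(n)}$ satisfies \eqref{eq:mix} with
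  $\gamma=\gamma_n$. This passes to the limit for bounded continuous functions
  of finitely many values, and extends to $\mathrm L^2$ by density. With Theorem
  \ref{th:gap}, it gives the lower bound on $\gamma_\infty$.

  Let $\bar Y_k=(Y_1+\dots+Y_k)/k$ and
  $C_k(t)=\Cov(\bar Y_k(0),\bar Y_k(t))$. By reversibility, the matrix
  $\Cov(X_i(0),X_j(t))$ is positive semi-definite and non-increasing in $t\ge0$.
  The same is then true for $Y$. So $C_k$ is non-increasing, and
  \[
    0\le C_k(t)\le C_*(t):=\sup_j\Cov(Y_j(0),Y_j(t)),
  \]
  with the analogous bound for each finite $n$. After scaling, Proposition
  \ref{pr:poly} applies with $\theta=2/3$ and $\nu=2$. So dominated convergence
  allows us to let $n\to\infty$ in Proposition \ref{pr:susc}:
  \begin{equation}\label{eq:susclim}
    \int_0^\infty C_k(t)\dd t\ge c\,k\ell_k^4,\qquad\text{$c$ universal}.
  \end{equation}

  Suppose that \eqref{eq:mix} holds for some $\gamma>0$, so that
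  $C_k(t)\le\ee^{-\gamma t}C_k(0)$. Lemma \ref{le:incr} gives
  $C_k(0)-C_k(t)\le t/(2k)$. Letting $t\to0$, we get $C_k(0)\le1/(2k\gamma)$.
  The integral in \eqref{eq:susclim} is then at most $1/(2k\gamma^2)$. Hence
  $\gamma\le C/(k\ell_k^2)$ for every $k$, and the first assertion is proved.

  For the second, let $\theta=2(1+\alpha)/3$, so that
  $\nu=(2+2\alpha)/(1-2\alpha)\ge2$ and $\ell_k^2\asymp k^{-\theta}$. By scaling
  and the monotonicity of $C_*$, we may assume \eqref{eq:H}. Proposition
  \ref{pr:poly} gives $C_*(t)\le C(1+t)^{-\nu}$. For the converse put
  $T=k^{1-\theta}$. Proposition \ref{pr:var}(b), applied to
  $f=(x_1+\dots+x_k)/k$, gives $C_k(0)\le CT^{-\nu}$. The bound
  \eqref{eq:susclim} reads $\int_0^\infty C_k\ge cT^{1-\nu}$. So, for a small
  fixed $\delta>0$,
  \[
    \frac T\delta\,C_k(\delta T)\ge\int_{\delta T}^{T/\delta}C_k(t)\dd t
    \ge(c-C\delta-C\delta^{\nu-1})T^{1-\nu}\ge\frac c2T^{1-\nu}.
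  \]
  Given $t\ge1$, choose $k$ with $t\le\delta T\le2t$. Then
  $C_*(t)\ge C_k(\delta T)\ge c't^{-\nu}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
  By Proposition \ref{pr:renyi}(a), $\dE X_1^{(n)}(0)\asymp\sum_{k\le n}\ell_k$.
  For $a_k=k^\alpha$ we have $A_k^{2/3}/k\asymp k^{(2\alpha-1)/3}$ and
  $\ell_k\asymp k^{-(1+\alpha)/3}$. For the jellium,
  $A_k^{2/3}/k\asymp(k-1+\zeta)^{2/3}k^{-1/3}$. Up to constants this is minimal
  at $k=\lceil\zeta\rceil$. For fixed $\zeta$ we have $\ell_k\asymp k^{-2/3}$.
  Now apply the three theorems.
\end{proof}

\appendix

\section{Log-concavity}\label{ap:lc}

We use Prékopa's theorem that marginals of log-concave functions are
log-concave. We also use the inequality of Brascamp and Lieb
\cite[Theorem 4.1]{BL76}: for a probability density $\ee^{-U}$ on a convex
domain, with $U$ smooth and $\nabla^2U>0$, one has
$\Var f\le\int\langle(\nabla^2U)^{-1}\nabla f,\nabla f\rangle\ee^{-U}$.

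\begin{lemma}[Non-smooth potentials]\label{le:BL}
  Let $\ee^{-U}$ be a probability density on an open convex set
  $O\subset\dR^d$, with $U$ finite and convex. Suppose that the Alexandrov
  Hessian satisfies $\nabla^2U\ge\mathsf Q\ge\delta\,\mathrm{Id}$ almost
  everywhere, for some $\delta>0$. Then for Lipschitz $f$,
  \[
    \Var f\le\int_O\sup_{u\ne0}\frac{(\nabla f\cdot u)^2}{\mathsf Q(u,u)}\,
    \ee^{-U}.
  \]
\end{lemma}

\begin{proof}
  Let $O'$ be a convex open set with compact closure in $O$, and mollify $U$ on
  $O'$. The singular part of the distributional Hessian of $U$ is non-negative.
  So the Hessian of the mollified function dominates the mollified Alexandrov
  Hessian. The latter is at least $\delta\,\mathrm{Id}$ and converges almost
  everywhere to $\nabla^2U$. Apply the smooth inequality on $O'$, pass to the
  limit by dominated convergence, and let $O'$ increase to $O$.
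\end{proof}

\begin{lemma}[Curvature of a truncated Gaussian]\label{le:trunc}
  Let $\mathsf n$ be the standard Gaussian density, and
  $h(\alpha,\beta)=-\log\int_\alpha^\beta\mathsf n$ for
  $\alpha<\beta\le+\infty$. Then $h$ is convex, increasing in $\alpha$ and
  decreasing in $\beta$. If $\alpha\ge-M$ with $M\ge0$, its Hessian in the
  direction $(p,p')$ is at least $\frac12\ee^{-M^2/2}p^2$.
\end{lemma}

\begin{proof}
  Let $x=\mathsf n(\alpha)\ee^h$ and $y=\mathsf n(\beta)\ee^h$ be the values at
  the endpoints of the Gaussian density conditioned on $(\alpha,\beta)$. Its
  mean is $\mu=x-y\in(\alpha,\beta)$. We have $\partial_\alpha h=x$ and
  $\partial_\beta h=-y$. A second differentiation shows that the Hessian equals
  \[
    xy\,(p-p')^2+x(\mu-\alpha)\,p^2+y(\beta-\mu)\,p'^2 ,
  \]
  where the terms containing $y$ are absent if $\beta=+\infty$. If
  $\alpha\ge-M$, the conditioned density is bounded by $x\ee^{M^2/2}$. A density
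  on $(\alpha,\infty)$ bounded by $\Lambda$ has mean at least
  $\alpha+1/(2\Lambda)$. Hence $x(\mu-\alpha)\ge\frac12\ee^{-M^2/2}$.
\end{proof}

\begin{lemma}[Log-concavity and increments]\label{le:incr}
  The function $\psi$ is log-concave. For every compactly supported step
  function $\mathsf h:\dR\to\dR^n$,
  \[
    \dE\exp\Big(\int\mathsf h\cdot\dd X\Big)
    \le\exp\Big(\frac12\int|\mathsf h|^2\dd t\Big).
  \]
  In particular $\dE(\int\mathsf h\cdot\dd X)^2\le\int|\mathsf h|^2$. By
  chaining, the oscillation of a line on an interval of length $\delta$ exceeds
  $y$ with probability at most $C\exp(-cy^2/\delta)$, with universal constants.
\end{lemma}

\begin{proof}
  The set $W$ is convex and $V$ is linear. By time discretization and Prékopa's
  theorem, the kernel of $\ee^{-tH}$ is the Gaussian kernel times a jointly
  log-concave function. Letting $t\to\infty$ shows that $\psi$ is log-concave.
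  By Prékopa's theorem again, the increments of $X$ along a finite grid have a
  log-concave density with respect to the law of Brownian increments. This
  remains true after an exponential tilt. By the Brascamp\,--\,Lieb inequality,
  the second derivative of $r\mapsto\log\dE\exp(r\int\mathsf h\cdot\dd X)$ is
  then at most $\int|\mathsf h|^2$. Its first derivative vanishes at $0$ by
  stationarity.
\end{proof}

\begin{theorem}[E.~Milman {\cite[Theorem 1.5]{Mil}}]\label{th:milman}
  There is a universal constant $C$ with the following property. Let $\mu$ be a
  log-concave probability measure on $\dR^d$ under which every $1$-Lipschitz
  function has variance at most $\sigma^2$. Then
  $\Var_\mu f\le C\sigma^2\int|\nabla f|^2\dd\mu$ for all locally Lipschitz $f$.
\end{theorem}

\section{Stochastic domination}\label{ap:dom}

The monotonicity that \cite{CGJ} proves for ordered real variables has the
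following known counterpart for paths. It is stated in \cite{CIWa} for
non-negative floors. This is no restriction, since the measures commute with
vertical translations.

\begin{lemma}[{\cite[Lemma 1.2]{CIWa}}]\label{le:CIW}
  For arbitrary positive tilts, $\mathbf P^{x,y,h}_{s,t}$ is stochastically
  non-decreasing in $x$, $y$ and $h$, and non-increasing in the tilts.
\end{lemma}

\begin{lemma}[Consequences]\label{le:dom}
  Let $x,y\in W$.
  \begin{enumerate}[(a)]
  \item As $T\to\infty$, $\mathbf P^{x,y,0}_{-T,T}$ converges to the stationary
    ensemble, and $\mathbf P^{x,y,0}_{0,T}$ to the diffusion started at $x$, in
    total variation on compact intervals.
  \item The stationary ensemble is stochastically non-increasing in the tilts.
  \item The function $P_tx_j$ is $1$-Lipschitz for the supremum norm on $W$.
  \item If $\varphi''$ is a constant and $X$ has the law
    $\mathbf P^{x',y',\varphi}_{s,t}$, then $X-\varphi$ has the law
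    $\mathbf P^{x'-\varphi(s),y'-\varphi(t),0}_{s,t}$ for the tilts
    $a_k-\varphi''$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $K_T$ be the kernel of $\ee^{-TH}$. As $K_1(x,\cdot)\in\mathrm L^2(W)$ and
  $\gamma_n>0$, we have $\ee^{T\cE}K_T(x,\cdot)\to\psi(x)\psi$ in
  $\mathrm L^2(W)$. This gives (a), see also \cite{DLZ}. Part (b) follows from
  (a) and Lemma \ref{le:CIW}.

  For (c), suppose that $x'\in W$ and $x'_k\le x_k+r$ for all $k$, with $r\ge0$.
  By Lemma \ref{le:CIW}, $\mathbf P^{x',y,0}_{0,T}$ is dominated by
  $\mathbf P^{x+r,y+r,r}_{0,T}$, which is $\mathbf P^{x,y,0}_{0,T}$ shifted by
  $r$. Letting $T\to\infty$ gives $P_tx_j(x')\le P_tx_j(x)+r$.

  Part (d) is the Cameron\,--\,Martin formula. It is the familiar equivalence
  between an area tilt and a parabolic floor, see \cite{FSp,BCG}.
\end{proof}

\end{document}
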